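# The exact $L^p$–$L^q$ norms of Radon transforms on Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the norm and all extremizers of the Radon transform from affine $j$-planes to affine $k$-planes in $\mathbb R^n$, for all $0\le j<k<n$ and all $p>1$ for which it maps $L^p$ to some $L^q$. For $j=0$ this proves the 1997 conjecture of Baernstein and Loss on the norm of the $k$-plane transform. At the endpoint exponent it proves the sharp inequality conjectured by Rubin. We also obtain the sharp form of Christ's mixed-norm estimate and a sharp Brascamp–Lieb inequality on flag manifolds. The proofs use a feedback-controlled Brownian motion on triangular matrices in place of rearrangement.

## 1. Introduction

Let $G_{n,j}$ be the Grassmannian of $j$-dimensional subspaces of $\mathbb R^n$. Compact Grassmannians and flag manifolds carry their rotation-invariant probability measures. An affine $j$-plane is written $\tau=(\phi,u)$, with $\phi\in G_{n,j}$ and $u\in\phi^\perp$. The space $A_{n,j}$ of these planes carries the measure $d\phi\,du$. For $0\le j<k<n$, the affine and compact Radon transforms are

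$$R_{j,k}f(\theta,v)=\int_{\phi\subset\theta}d\phi\int_{\theta\cap\phi^\perp}f(\phi,v+x)\,dx,\qquad \mathcal F_{j,k}f(\theta)=\int_{\phi\subset\theta}f(\phi)\,d\phi .$$

Thus $R_{0,k}$ is the $k$-plane transform. For the inversion theory of these operators on $L^p$, see Rubin and Wang [RW].

Apart from the trivial case $p=q=1$, the operator $R_{j,k}:L^p\to L^q$ is bounded exactly when

$$1<p\le\frac{n+1}{k+1},\qquad (n-k)p'=(n-j)q'=:r. \tag{1.1}$$

The parameter $r$ ranges over $[n+1,\infty)$. We have $r/p=r-n+k$ and $r/q=r-n+j$.

### Previous results

Boundedness is due to Oberlin–Stein [OS], Drury [D1] and Christ [C1] for $j=0$, and to Drury [D2] for $j>0$.

Baernstein and Loss [BL] conjectured that, for $j=0$ and all exponents (1.1), the function $(1+|x|^2)^{-(n-k)/(2(p-1))}$ is an extremizer. They proved this for $q=2$, using Lieb's sharp Hardy–Littlewood–Sobolev inequality, and for $k=2$ with $q$ an integer. The endpoint $q=n+1$ was settled by Christ [C2] for $k=n-1$ and by Drouot [Dt] for all $k$. Uniqueness there is due to Christ [C2] and Flock [F]. These proofs rest on rearrangement inequalities for multilinear forms, which require integer $q$. To my knowledge the other cases were open, even for the Radon transform in the plane.

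For $j>0$, Rubin [R, Conjecture 2.4] conjectured the norm at the endpoint $r=n+1$. He showed that this conjectured value is equivalent to the contractivity statement (1.5) below.

### New results

Write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\langle\tau\rangle=(1+\operatorname{dist}(0,\tau)^2)^{1/2}$. For a linear or affine map $g$ and a subspace $U$, let $|g|_U$ be the factor by which $g$ multiplies volume in $U$, with $|g|_{\{0\}}=1$. Put

$$\gamma(a)=\pi^{-a/2}\Gamma(a/2),\qquad C_{p,q,r}=\gamma(r/q)^{1/p'}\,\gamma(r/p)^{-1/q'}\,\gamma(r)^{1/p-1/q}.$$

**Theorem 1.** *Let $0\le j<k<n$ and assume (1.1). Then*

$$\|R_{j,k}f\|_{L^q(A_{n,k})}\le C_{p,q,r}\|f\|_{L^p(A_{n,j})}. \tag{1.2}$$

*If $p<\frac{n+1}{k+1}$, equality holds exactly for*

$$f(\tau)=c\,\big(\lambda^2+\operatorname{dist}(z,\tau)^2\big)^{-\frac{n-k}{2(p-1)}},\qquad c\in\mathbb C,\ \lambda>0,\ z\in\mathbb R^n.$$

*If $p=\frac{n+1}{k+1}$, equality holds exactly for $f(\tau)=c\,\big(|M|_\phi\langle M\tau\rangle\big)^{-(k+1)}$, with $M$ an invertible affine map.*

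The endpoint constant is the one Rubin predicted. His proposed extremizers lack the factor $|M|_\phi$, which is needed when $j>0$.

We deduce Theorem 1 from two inequalities with larger symmetry groups.

**Theorem 2.** *Assume (1.1) with $j=0$. Then*

$$\Big(\int_{G_{n,k}}\|R_{0,k}f(\theta,\cdot)\|_{L^q(\theta^\perp)}^{\,r}\,d\theta\Big)^{1/r}\le C_{p,q,r}\|f\|_{L^p(\mathbb R^n)}. \tag{1.3}$$

*Equality holds exactly for $f(x)=c\langle Mx\rangle^{-r/p}$, with $M$ an invertible affine map.*

Since $r\ge q$, this already implies the Baernstein–Loss conjecture. With an unspecified constant, (1.3) is due to Christ [C1]. The case $k=1$, $q=2$ is one of the sharp affine inequalities of Haddad and Ludwig [HL].

**Theorem 3.** *Let $0=d_0<d_1<\dots<d_l<d_{l+1}=d$ and $\alpha_i=(d_{i+1}-d_{i-1})/d$. For nonnegative $F_i\in L^1(G_{d,d_i})$,*

$$\int_{V_1\subset\dots\subset V_l}\ \prod_{i=1}^lF_i(V_i)^{\alpha_i}\le\prod_{i=1}^l\Big(\int_{G_{d,d_i}}F_i\Big)^{\alpha_i}. \tag{1.4}$$

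*In particular, for $0<j<k<n$,*

$$\|\mathcal F_{j,k}f\|_{L^{n/j}(G_{n,k})}\le\|f\|_{L^{n/k}(G_{n,j})}. \tag{1.5}$$

*Equality holds in (1.5) exactly for $f(\phi)=c\,|g|_\phi^{-k}$, with $g\in GL_n(\mathbb R)$.*

Section 2 proves an abstract inequality, which is the main new tool. Section 3 verifies its hypotheses on flag manifolds. Section 4 treats equality, and Sections 5 and 6 deduce the theorems.

## 2. An inequality for localization processes

The argument of this section builds on the duality between entropy and Brascamp–Lieb inequalities [CC], on Lehec's use of Föllmer's drift [L], and on Eldan's stochastic localization [E]. The new ingredient is a feedback drift whose gain $K$ tends to infinity.

Let $W$ be a standard Brownian motion in a finite-dimensional Euclidean space, with its usual filtration $(\mathscr F_t)$. For a bounded progressively measurable process $a$, put

$$\mathcal E_t(a)=\exp\Big(\int_0^ta\cdot dW-\tfrac12\int_0^t|a|^2\Big).$$

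This is a martingale, and

$$\mathcal E_t(a+b)=\mathcal E_t(a)\,\mathcal E_t(b)\,e^{-\int_0^ta\cdot b}. \tag{2.1}$$

Let $\pi_i:X\to X_i$, $1\le i\le l$, be Borel maps of Polish spaces, and let $\pi_0$ be the identity of $X_0=X$. Let $\nu$ be a probability measure on $X$, and put $\nu_i=(\pi_i)_*\nu$. For $0\le i\le l$ and $y\in X_i$, let $Z^i_t(y)$ be uniformly bounded, continuous, adapted processes, and put $P^i_t(y)=\mathcal E_t(Z^i(y))$. All these are assumed jointly measurable in $y$ and the sample point. We drop the superscript $0$.

**Theorem 4.** *Let $\alpha_1,\dots,\alpha_l>0$. Suppose that:*

*(a) there is an $\mathscr F_\infty$-measurable random point $\Xi\in X$ such that the conditional law of $\pi_i\Xi$ given $\mathscr F_t$ is $P^i_t\nu_i$, for all $t$ and $0\le i\le l$;*

*(b) $Z_t(\xi)=\sum_{i=1}^l\alpha_iZ^i_t(\pi_i\xi)$.*

*Then, for nonnegative $F_i\in L^1(\nu_i)$,*

$$\int_X\prod_{i=1}^l(F_i\circ\pi_i)^{\alpha_i}\,d\nu\le\prod_{i=1}^l\Big(\int F_i\,d\nu_i\Big)^{\alpha_i}. \tag{2.2}$$

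**Proof.** By monotone limits and homogeneity, assume that each $F_i$ is bounded above and away from zero, and that $\int F_i\,d\nu_i=1$. Let $S$ be the left side of (2.2). Set

$$h=S^{-1}\prod_i(F_i\circ\pi_i)^{\alpha_i},\qquad \mu=h\nu,\qquad D=\int\log h\,d\mu .$$

Then $S\le1$ is equivalent to

$$\sum_i\alpha_i\int\log (F_i\circ\pi_i)\,d\mu\le D. \tag{2.3}$$

We use (a) in the following form. If $\Phi(y)\ge0$ is jointly measurable with respect to $y$ and $\mathscr F_t$, then

$$\mathbb E\,\Phi(\pi_i\Xi)=\int\mathbb E\big[P^i_t(y)\Phi(y)\big]\,d\nu_i(y). \tag{2.4}$$

*Step 1: the control.* Fix $K>0$, and let $B$ be a bound for $|Z|$. Define

$$\Psi(a)_t=\frac{\int Z_t(\xi)\,P_t(\xi)\,e^{-K\int_0^ta\cdot Z(\xi)}\,d\mu(\xi)}{\int P_t(\xi)\,e^{-K\int_0^ta\cdot Z(\xi)}\,d\mu(\xi)}.$$

Then $|\Psi(a)|\le B$. The derivative of $\Psi$ along a segment is a covariance, which gives

$$|\Psi(a)_t-\Psi(\tilde a)_t|\le KB^2\int_0^t|a-\tilde a|.$$

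Picard iteration therefore produces a bounded progressively measurable process $m$ with $m=\Psi(m)$. Put $b=(K+1)m$.

*Step 2: a change of measure.* Let $\mathscr G_t=\sigma(\Xi)\vee\mathscr F_t$ and

$$\Lambda_t=h(\Xi)\,\mathcal E_t(Km)\,e^{-K\int_0^tm\cdot Z(\Xi)}.$$

By (2.1) and (2.4),

$$\mathbb E[\Lambda_t\Phi(\Xi)]=\int\mathbb E\big[\mathcal E_t(Z(\xi)+Km)\,\Phi(\xi)\big]\,d\mu(\xi).$$

Hence $\Lambda$ is a $(\mathscr G_t)$-martingale of mean one. Write $\widehat{\mathbb E}Y=\mathbb E[\Lambda_tY]$ for $\mathscr G_t$-measurable $Y$. Under $\widehat{\mathbb E}$, the point $\Xi$ has law $\mu$. The equation $m=\Psi(m)$ says that

$$\widehat{\mathbb E}[Z_t(\Xi)\mid\mathscr F_t]=m_t. \tag{2.5}$$

Let

$$N_t=\mathbb E[\Lambda_t\mid\mathscr F_t]=\int\mathcal E_t(Z(\xi)+Km)\,d\mu(\xi).$$

The stochastic Fubini theorem gives $dN=N(m+Km)\cdot dW$, so $N=\mathcal E(b)$. By Girsanov's theorem, $\widehat{\mathbb E}\int_0^tm\cdot dW=(K+1)I_t$, where $I_t=\widehat{\mathbb E}\int_0^t|m|^2$. Together with (2.5), this yields

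$$\widehat{\mathbb E}\log\Lambda_t=D+\big(K(K+1)-\tfrac12K^2-K\big)I_t=D+\tfrac12K^2I_t,$$

$$\widehat{\mathbb E}\log N_t=\tfrac12(K+1)^2I_t .$$

Consequently

$$\varepsilon_t:=\mathbb E[\Lambda_t\log\Lambda_t]-\mathbb E[N_t\log N_t]=D-(K+\tfrac12)I_t .$$

Jensen's inequality gives $\varepsilon_t\ge0$, so

$$I_t\le D/(K+\tfrac12). \tag{2.6}$$

*Step 3: $\varepsilon_t\to0$.* By (2.6), $\mathbb E[\Lambda_t\log\Lambda_t]$ is bounded in $t$. So $\Lambda$ is uniformly integrable. It has a limit $\Lambda_\infty$, with

$$\Lambda_t=\mathbb E[\Lambda_\infty\mid\mathscr G_t],\qquad N_t=\mathbb E[\Lambda_\infty\mid\mathscr F_t].$$

Since $\Xi$ is $\mathscr F_\infty$-measurable, so is $\Lambda_\infty$. Hence $N_t\to\Lambda_\infty$ almost surely as well. By Fatou's lemma and Jensen's inequality, both terms defining $\varepsilon_t$ converge to the finite number $\mathbb E[\Lambda_\infty\log\Lambda_\infty]$.

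*Step 4: the marginals.* Put

$$Y^i_t=F_i(\pi_i\Xi)\,N_t\,e^{-\int_0^tb\cdot Z^i(\pi_i\Xi)}.$$

By (2.4) and (2.1),

$$\mathbb EY^i_t=\int F_i(y)\,\mathbb E\,\mathcal E_t(Z^i(y)+b)\,d\nu_i(y)=1.$$

Jensen's inequality now gives $\widehat{\mathbb E}\log(Y^i_t/\Lambda_t)\le0$. That is,

$$\int\log(F_i\circ\pi_i)\,d\mu\le\varepsilon_t+\widehat{\mathbb E}\int_0^tb\cdot Z^i(\pi_i\Xi).$$

Multiply by $\alpha_i$ and sum. By (b), (2.5) and (2.6),

$$\sum_i\alpha_i\int\log(F_i\circ\pi_i)\,d\mu\le\varepsilon_t\sum_i\alpha_i+(K+1)I_t\le\varepsilon_t\sum_i\alpha_i+\frac{K+1}{K+\frac12}\,D.$$

Let $t\to\infty$ and then $K\to\infty$. This proves (2.3). ∎

## 3. Localization on flag manifolds

### 3.1. Measures and densities

In $\mathbb R^d$ put $e=e_d$ and $H=e^\perp$. Let $\Pi_U$ be the orthogonal projection onto $U$, and put $w(U)=|\Pi_Ue|$. Let $\mathcal T$ be the group of upper triangular matrices with positive diagonal. It preserves $H$.

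Let $X$ be the set of flags $\xi=(V_1\subset V_2\subset\cdots)$ of dimensions $d_1<d_2<\cdots$ with $V_1\not\subset H$. We append $V_0=0$ and a last term $\mathbb R^d$ to each flag. Fix $s\ge0$, and let $\nu$ be the probability measure proportional to $w(V_1)^s\,d\xi$.

For $g\in\mathcal T$, the density of $(g^{-1})_*\nu$ with respect to $\nu$ is

$$J(g,\xi)=\prod_{a\ge1}\Big(\frac{|g|_{V_a}}{|g|_{V_{a-1}}}\Big)^{z_a}\cdot\Big(\frac{|g|_{\mathbb R^d}\,|g|_{V_1\cap H}}{|g|_H\,|g|_{V_1}}\Big)^s,\qquad z_a=d_{a-1}+d_a-d. \tag{3.1}$$

The first factor is the Jacobian of $\xi\mapsto g\xi$, read off from the graded tangent space $\bigoplus_{a<b}\operatorname{Hom}(V_a/V_{a-1},V_b/V_{b-1})$. The second is $(w(gV_1)/w(V_1))^s$. Indeed, $g$ multiplies the last coordinate by $g_{dd}=|g|_{\mathbb R^d}/|g|_H$, and it multiplies distances from $V_1\cap H$ within $V_1$ by $|g|_{V_1}/|g|_{V_1\cap H}$.

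We use two systems of $\mathcal T$-equivariant maps $\pi_i$. In each, $J_i(g,\cdot)$ is the density of $(g^{-1})_*\nu_i$ with respect to $\nu_i$.

**System A.** Take $s=0$, $\pi_i\xi=V_i$, and $\alpha_i$ as in Theorem 3. Then

$$J_i=(\det g)^{d_i}|g|_{V_i}^{-d},\qquad J=(\det g)^{d_l}\prod_{i=1}^l|g|_{V_i}^{-d\alpha_i}.$$

**System B.** Take $s>0$, $d=n+1$, $r=n+1+s$, and flags $L\subset E$ of dimensions $1$ and $k+1$. The three maps give $L$, $E$ and $\theta=E\cap H\in G_{n,k}$. Their weights are

$$\alpha_1=\frac{k+1+s}{r},\qquad\alpha_2=\frac nr,\qquad\alpha_3=\frac sr .$$

By rotation invariance, $\nu_1\propto w(L)^s\,dL$, $\nu_2\propto w(E)^s\,dE$ and $\nu_3=d\theta$. Thus

$$\begin{aligned}J&=(\det g)^{k+1}g_{dd}^s\,|g|_L^{-(k+1+s)}|g|_E^{-n},& J_1&=(\det g)\,g_{dd}^s\,|g|_L^{-r},\\ J_2&=(\det g)^{k+1}g_{dd}^s\,|g|_E^{-r}|g|_\theta^{s},& J_3&=|g|_H^k\,|g|_\theta^{-n}.\end{aligned}$$

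In both systems, comparison of exponents gives

$$J(g,\xi)=\prod_iJ_i(g,\pi_i\xi)^{\alpha_i}. \tag{3.2}$$

Each of these densities is a monomial $\prod_U|g|_U^{c_U}$, where the subspaces $U$ depend equivariantly on the point. To such a monomial associate the symmetric matrix $\sum_Uc_U\Pi_U$. Call it $Z(\xi)$ for $J$ and $Z_i(y)$ for $J_i$.

**Lemma 5.** *For each of these monomials,*

$$\sum_Uc_U\big(\dim U(\dim U+1)+2s|\Pi_Ue|^2\big)=\operatorname{tr}\Big[\Big(\sum_Uc_U\Pi_U\Big)^2\Big].$$

**Proof.** For $J_3$ in System B, both sides equal $kn(n-k)$. All the other monomials are instances of (3.1). For these, put

$$n_a=d_a-d_{a-1},\qquad Y=\sum_az_a(\Pi_{V_a}-\Pi_{V_{a-1}}),\qquad v=\Pi_{V_1}e/w(V_1).$$

Then $Z=Y+s(ee^T-vv^T)$. Since $\sum_an_az_a=0$,

$$\sum_Uc_U\dim U(\dim U+1)=\sum_an_az_a(z_a+d+1)+2s(d-d_1)=\operatorname{tr}Y^2+2s(d-d_1).$$

Also,

$$2s\sum_Uc_U|\Pi_Ue|^2=2s\,e^TZe=2s\,e^TYe+2s^2\big(1-(v^Te)^2\big).$$

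Because $Yv=(d_1-d)v$, these two expressions add up to $\operatorname{tr}Z^2$. ∎

Give the symmetric matrices the inner product $A\cdot B=\frac12\operatorname{tr}(AB)$. The left side of Lemma 5 is linear in the exponents, so (3.2) yields the pointwise identities

$$Z=\sum_i\alpha_i\,Z_i\circ\pi_i,\qquad |Z|^2=\sum_i\alpha_i|Z_i\circ\pi_i|^2. \tag{3.3}$$

### 3.2. The process

**Proposition 6.** *Inequality (2.2) holds in Systems A and B. Equality holds for $F_i=J_i(g,\cdot)$, for any $g\in\mathcal T$.*

**Proof.** The equality statement follows from (3.2). For the inequality we verify the hypotheses of Theorem 4.

Let $W$ be standard Brownian motion in the symmetric matrices. Its entries $W_{ab}$, $a\le b$, are independent, with variance $t$ off the diagonal and $2t$ on it. Let $M$ be the upper triangular matrix with $M+M^T=W$. Define $g_t\in\mathcal T$ by the linear Itô equation

$$dg=(dM+\Delta\,dt)\,g,\qquad g_0=I,\qquad \Delta=\operatorname{diag}\big(\tfrac14-\tfrac a2\big)_{a=1}^d-\tfrac s2\,ee^T.$$

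Since $dM^TdM=\operatorname{diag}(a-\frac12)\,dt$, we have

$$d(g^Tg)=g^T(dW-s\,ee^T dt)\,g.$$

Fix a subspace $U$ and put $\Pi=\Pi_{g_tU}$. The number $|g|_U^2$ is the determinant of the form $g^Tg$ restricted to $U$. Moreover, $\operatorname{tr}(\Pi\,dW\,\Pi\,dW)=\dim U(\dim U+1)\,dt$. Itô's formula for $\log\det$ therefore gives

$$d\log|g_t|_U=\Pi\cdot dW-\tfrac14\big(\dim U(\dim U+1)+2s|\Pi e|^2\big)\,dt.$$

By Lemma 5,

$$d\log J(g_t,\xi)=Z(g_t\xi)\cdot dW-\tfrac12|Z(g_t\xi)|^2\,dt,$$

and likewise for each $J_i$. So we may take

$$Z_t(\xi)=Z(g_t\xi),\quad P_t=J(g_t,\cdot),\qquad Z^i_t(y)=Z_i(g_ty),\quad P^i_t=J_i(g_t,\cdot).$$

Hypothesis (b) follows from (3.3).

For (a) we use the classical argument for convergence of Brownian motion to the boundary of a symmetric space (cf. [MM]). The diagonal entries satisfy

$$\log g_{aa}=M_{aa}-\tfrac12(a+s\mathbf 1_{a=d})\,t.$$

Thus, almost surely, $g_{cc}/g_{aa}$ decays exponentially for $a<c$. Write $g_t=\delta_tu_t$, with $\delta_t$ diagonal and $u_t$ unipotent. Then

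$$du_{ab}=\sum_{a<c\le b}\frac{g_{cc}}{g_{aa}}\,u_{cb}\,dM_{ac}.$$

By induction on $b-a$, each $u_{ab}$ has finite total quadratic variation almost surely, and so converges. Hence $u_t\to u_\infty$.

For every flag $\xi$ transverse to the standard flag, $\delta_t^{-1}\xi$ converges to the flag $\xi^-$ spanned by $e_d,e_{d-1},\dots$. Therefore $P_t\nu=(g_t^{-1})_*\nu$ converges weakly to the point mass at $\Xi=u_\infty^{-1}\xi^-\in X$.

For bounded continuous $\varphi$, the process $\int\varphi P_t\,d\nu$ is a bounded martingale with limit $\varphi(\Xi)$. So $P_t\nu$ is the conditional law of $\Xi$ given $\mathscr F_t$. By equivariance, its image under $\pi_i$ is $P^i_t\nu_i$. This proves (a). ∎

## 4. The cases of equality

**Lemma 7.** *Let $0<d_1<d_2<d$. If $\varphi,\psi$ are measurable and $\varphi(V_1)=\psi(V_2)$ for almost every flag $V_1\subset V_2$ of these dimensions, then $\varphi$ and $\psi$ are almost everywhere constant.*

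**Proof.** Their common lift to $O(d)$ is right-invariant under $O(d_1)\times O(d-d_1)$ and under $O(d_2)\times O(d-d_2)$. These subgroups generate $O(d)$. ∎

**Proposition 8.** *Consider System A with two subspaces, or System B. If equality holds in (2.2) and all $\int F_i\,d\nu_i=1$, then $F_1=J_1(g,\cdot)$ for some $g\in\mathcal T$.*

The combination of centering and second variation below follows Frank and Lieb [FL]. Step 5 is a Grassmannian version of a result on isotropic sections due to Myroshnychenko–Ryabogin–Saroglou and Purnaras–Saroglou (see [PS]).

**Proof.** In both systems, $\alpha_1<1$ and $\beta:=\sum_{i\ge2}\alpha_i<1$. The function $G=\prod_{i\ge2}(F_i\circ\pi_i)^{\alpha_i}$ depends only on $V_2$. It lies in $L^1(\nu_2)$ by Hölder's inequality. By assumption, $\mu=F_1^{\alpha_1}G\,\nu$ is a probability measure. We regard functions on $X_i$ as functions on $X$.

*Step 1: positivity.* Replace $F_1$ by $F_1+\epsilon$. The left side of (2.2) gains at least $\epsilon^{\alpha_1}\int_{\{F_1=0\}}G\,d\nu$, while the right side gains $O(\epsilon)$. So $G=0$ almost everywhere on $\{F_1=0\}$.

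Adding $\epsilon$ to all $F_i$ with $i\ge2$, and using $\beta<1$, shows in the same way that $F_1=0$ almost everywhere on $\{G=0\}$. By Lemma 7, $F_1>0$ almost everywhere.

*Step 2: variations.* For bounded $\varphi_i$, inequality (2.2) gives

$$\log\int e^{\epsilon\sum_i\alpha_i\varphi_i}\,d\mu\le\sum_i\alpha_i\log\int e^{\epsilon\varphi_i}F_i\,d\nu_i,$$

with equality at $\epsilon=0$. The first-order terms give $(\pi_i)_*\mu=F_i\nu_i$. In particular,

$$F_1(V_1)^{1-\alpha_1}=Q(V_1):=\int_{V_2\supset V_1}G(V_2)\,dV_2. \tag{4.1}$$

The second-order terms give, also for vector-valued $\varphi_i$,

$$\sum_i\alpha_i\operatorname{Var}_\mu(\varphi_i)-\operatorname{Var}_\mu\Big(\sum_i\alpha_i\varphi_i\Big)\ge0. \tag{4.2}$$

*Step 3: centering.* On $\{g\in\mathcal T:\det g=1\}$, consider

$$\Phi(g)=\int\log J_1(g,V_1)\,d\mu=s\log g_{dd}-(d+s)\int\log|g|_{V_1}\,d\mu .$$

Let $N=\|\wedge^{d_1}g\|$, which tends to infinity as $g$ leaves compact sets. Along any such sequence, a subsequence of $N^{-1}\wedge^{d_1}g$ converges to a nonzero operator. The kernel of this operator contains the Plücker vectors of only a null set of $V_1$.

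Along that subsequence, $\log|g|_{V_1}/\log N\to1$ almost everywhere. This ratio is uniformly bounded because $\det\wedge^{d_1}g=1$. Hence $\int\log|g|_{V_1}\,d\mu=(1+o(1))\log N$. If $s>0$, then $d_1=1$ and $g_{dd}\le N$. So in all cases $\Phi(g)\le-(d+o(1))\log N$, and $\Phi$ attains its maximum.

At a maximum, differentiation gives $\operatorname{tr}\big(Y\int Z_1(gV_1)\,d\mu\big)=0$ for all traceless upper triangular $Y$. As $Z_1$ is symmetric and traceless, $\int Z_1(gV_1)\,d\mu=0$.

By (3.2), pushing $\mu$ and all $F_i\nu_i$ forward by $g$ gives another case of equality. We may therefore assume that $\int Z_1\,d\mu=0$. It remains to prove that $F_1$ is then constant.

*Step 4: isotropy.* Put $m_i=\int Z_i\,d\mu$, so that $m_1=0$. Take $\varphi_i=Z_i$ in (4.2). By (3.3) and Cauchy–Schwarz,

$$\sum_i\alpha_i|m_i|^2\le\Big|\sum_i\alpha_im_i\Big|^2\le\beta\sum_i\alpha_i|m_i|^2.$$

So all $m_i$ vanish, and the nonnegative quadratic form (4.2) vanishes at $(Z_i)_i$. The associated bilinear form then vanishes on the pair $(Z_i)_i$, $(\varphi_1,0,\dots)$, for every bounded $\varphi_1$. This says that $\mathbb E_\mu[Z-Z_1\mid V_1]=0$.

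From (3.1),

$$Z-Z_1=(d-d_1)\Pi_{V_2^\perp}-(d-d_2)\Pi_{V_1^\perp}.$$

Therefore, for almost every $V_1$,

$$\int_{V_2\supset V_1}G(V_2)\,\Pi_{V_2^\perp}\,dV_2=\kappa\,Q(V_1)\,\Pi_{V_1^\perp},\qquad\kappa=\frac{d-d_2}{d-d_1}<1. \tag{4.3}$$

*Step 5: $Q$ is constant.* Suppose first that $G\in L^1(dV_2)$ and that (4.3) holds almost everywhere on an open set. We show that $Q$ is locally constant there.

Lift $G$ and $Q$ to functions of $o\in O(d)$, with $V_i=o\,\mathbb R^{d_i}$. Let $u$ range over $O(d-d_1)$, acting on the last $d-d_1$ coordinates. Let $\Pi$ be the projection onto the last $d-d_2$ coordinates. For $a,b>d_1$, put

$$T_{ab}(o)=\int(u\Pi u^T)_{ab}\,G(ou)\,du .$$

Then $Q(o)=\int G(ou)\,du$, and (4.3) reads $T_{ab}=\kappa\delta_{ab}Q$.

Fix $c\le d_1$. For $y\perp\mathbb R^{d_1}$, let $\partial_y$ be the left-invariant vector field generated by $ye_c^T-e_cy^T$. In the sense of distributions,

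$$\partial_y[G(\cdot\,u)]=(\partial_{u^Ty}G)(\cdot\,u),\qquad \partial_yG=\partial_{\Pi y}G.$$

The second identity holds because $G$ depends only on $V_2$. Hence

$$\sum_{b>d_1}\partial_{e_b}T_{ab}=\int(\partial_{\Pi u^Te_a}G)(\cdot\,u)\,du=\partial_{e_a}Q.$$

On the open set, the left side equals $\kappa\,\partial_{e_a}Q$. So $\partial_{e_a}Q=0$ there for all $c\le d_1<a$, and $Q$ is locally constant.

In System A this applies on the whole Grassmannian. In System B, apply it to $G\,\mathbf 1_{\{w(E)>\epsilon\}}\in L^1(dE)$. On the connected open set $\{L:w(L)>\epsilon\}$, this cutoff changes neither side of (4.3), since $w(E)\ge w(L)$ for $E\supset L$. Let $\epsilon\to0$.

In both systems $Q$ is constant, and by (4.1) so is $F_1$. ∎

## 5. Proofs of Theorems 2 and 3

Identify $\mathbb R^n$ with $H\subset\mathbb R^{n+1}$. For $\tau\in A_{n,j}$, let $\hat\tau\in G_{n+1,j+1}$ be the linear span of $\tau+e$. We use the standard projective correspondence [R, Lemma 3.1]. It states that, with positive constants $c$ depending only on the dimensions,

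$$d\hat\tau=c\,\langle\tau\rangle^{-(n+1)}d\tau,\qquad R_{j,k}f(\zeta)=c\,\langle\zeta\rangle^{-(j+1)}\,\mathcal F_{j+1,k+1}\tilde f(\hat\zeta), \tag{5.1}$$

where $\tilde f(\hat\tau)=\langle\tau\rangle^{k+1}f(\tau)$.

Every $g\in\mathcal T$ with $g_{dd}=1$ has the form $g(x+e)=Mx+e$ with $M$ affine. In that case

$$|g|_{\hat\tau}=|M|_\phi\,\langle M\tau\rangle/\langle\tau\rangle. \tag{5.2}$$

Multiplying $g$ or $M$ on the left by an orthogonal map does not change these quantities. By the QR decomposition, triangular maps therefore give the same families of functions as arbitrary invertible maps.

In all three theorems it suffices to treat $f\ge0$. Indeed, if $f\neq 0$ is an extremizer, then so is $|f|$, which we show to be positive almost everywhere. Equality in the triangle inequality then makes the phase of $f$ agree with that of its transform on almost every incident pair. By Lemma 7, the phase is constant.

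**Proof of Theorem 3.** Inequality (1.4) is Proposition 6 for System A. For $(d_1,d_2,d)=(j,k,n)$, the weights are $k/n$ and $1-j/n$, so (1.4) is the bilinear form of (1.5).

An extremizer $f\ge0$ of (1.5), paired with a norming function for $\mathcal F_{j,k}f$, gives equality in (1.4). By Proposition 8, $f^{n/k}=c\,|g|_\phi^{-n}$. The converse is contained in Proposition 6. ∎

**The constant.** We have $\int_{\mathbb R^m}\langle x\rangle^{-a}dx=\gamma(a-m)/\gamma(a)$ for $a>m$. For $f_0(\tau)=\langle\tau\rangle^{-r/p}$ on $A_{n,j}$, this gives

$$R_{j,k}f_0(\zeta)=\frac{\gamma(r/q)}{\gamma(r/p)}\langle\zeta\rangle^{-r/q},\qquad\|f_0\|_p^p=\frac{\gamma(r/q)}{\gamma(r)},\qquad\int_{\theta^\perp}\langle v\rangle^{-r}dv=\frac{\gamma(r/p)}{\gamma(r)}.$$

So $f_0$ gives equality in (1.2), and also in (1.3) when $j=0$.

**Proof of Theorem 2.** Put $s=r-n-1\ge0$ and use System B. If $s=0$, omit the third map, which leaves an instance of System A. We have $\alpha_1=1/p$ and $\alpha_2=1/q'$.

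Parametrize $L\subset E$ by $(x,\theta)\in\mathbb R^n\times G_{n,k}$, and put $v=\Pi_{\theta^\perp}x$. By (5.1) and $w(\hat\tau)=\langle\tau\rangle^{-1}$,

$$\nu\propto\langle x\rangle^{-r/p}\langle v\rangle^{-r/q'}dx\,d\theta,\qquad\nu_1\propto\langle x\rangle^{-r}dx,\qquad\nu_2\propto\langle v\rangle^{-r}d\theta\,dv.$$

Apply Proposition 6 with

$$F_1=f^p\langle x\rangle^r,\qquad F_2=\eta^{q'}\langle v\rangle^r,\qquad F_3=\psi^{r/s},$$

taking $\psi=1$ when $s=0$. The weights cancel, and we obtain

$$\int_{G_{n,k}}\psi(\theta)\int_{\theta^\perp}R_{0,k}f(\theta,v)\,\eta(\theta,v)\,dv\,d\theta\le C\,\|f\|_p\,\|\eta\|_{q'}\,\|\psi\|_{r/s}.$$

Equality holds when all $F_i$ are constant, and then $f$ is a multiple of $f_0$.

Since $1/q=1/r+s/r$, the supremum of the left side over normalized $\eta$ and $\psi$ is the left side of (1.3). So (1.3) holds with the constant $C$, and $f_0$ is an extremizer. Hence $C=C_{p,q,r}$.

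The supremum over $\eta,\psi$ is attained. By Propositions 6 and 8, a nonzero $f\ge0$ is therefore extremal exactly when $f^p\langle x\rangle^r=c\,|g|_{\hat x}^{-r}$ for some $g\in\mathcal T$. By (5.2), this means $f=c\langle Mx\rangle^{-r/p}$. ∎

## 6. Proof of Theorem 1

### The inequality

Let $f\ge0$. For $\phi\in G_{n,j}$, put $f_\phi=f(\phi,\cdot)$ and $a(\phi)=\|f_\phi\|_{L^p(\phi^\perp)}$. For $\theta\supset\phi$, put

$$U_{\phi,\theta}(v)=\int_{\theta\cap\phi^\perp}f_\phi(v+x)\,dx,\qquad A(\phi,\theta)=\|U_{\phi,\theta}\|_{L^q(\theta^\perp)}.$$

Thus $U_{\phi,\theta}$ is the $(k-j)$-plane transform of $f_\phi$ in $\phi^\perp\cong\mathbb R^{n-j}$. The same $p,q,r$ satisfy (1.1) for that transform, because $r\ge n-j+1$. Theorem 2 gives

$$\Big(\int_{\theta\supset\phi}A(\phi,\theta)^r\,d\theta\Big)^{1/r}\le C_{p,q,r}\,a(\phi). \tag{6.1}$$

Let $b\ge0$ be a function on $G_{n,k}$ with $\|b\|_{q'}=1$. Put $h=b^{r'}$ and $\mathcal F^*h(\phi)=\int_{\theta\supset\phi}h\,d\theta$. Apply Minkowski's inequality, then Hölder's inequality in $\theta$ together with (6.1), then Hölder's inequality in $\phi$:

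$$\begin{aligned}\int\|R_{j,k}f(\theta,\cdot)\|_q\,b(\theta)\,d\theta&\le\iint_{\phi\subset\theta}A(\phi,\theta)\,b(\theta)\\&\le C_{p,q,r}\int a\,(\mathcal F^*h)^{1/r'}d\phi\\&\le C_{p,q,r}\,\|f\|_p\,\|\mathcal F^*h\|_{p'/r'}^{1/r'}.\end{aligned} \tag{6.2}$$

Put $t=(r-1)/n\ge1$. Then $p'/r'=tn/(n-k)$ and $q'/r'=tn/(n-j)$. By Jensen's inequality and the dual of (1.5),

$$\|\mathcal F^*h\|_{p'/r'}^{\,t}\le\|\mathcal F^*(h^t)\|_{n/(n-k)}\le\|h^t\|_{n/(n-j)}=1. \tag{6.3}$$

For $j=0$, the operator $\mathcal F^*$ is the mean and the second inequality is trivial. Taking the supremum over $b$ proves (1.2).

### Equality at the endpoint

Suppose $r=n+1$. By (5.1), inequality (1.2) is equivalent to (1.5) for $\tilde f$, in dimensions $(j+1,k+1,n+1)$. By Theorem 3 and (5.2), the extremizers are exactly

$$f(\tau)=c\,\langle\tau\rangle^{-(k+1)}|g|_{\hat\tau}^{-(k+1)}=c\,\big(|M|_\phi\langle M\tau\rangle\big)^{-(k+1)}.$$

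### Equality away from the endpoint

Suppose $r>n+1$. Translates and dilates of $f_0$ are extremizers. Conversely, let $f\ge0$ be a nonzero extremizer, and choose $b$ attaining the supremum above. Then every step of (6.2) and (6.3) is an equality.

Since $t>1$, equality in Jensen's inequality gives $h(\theta)=\mathcal F^*h(\phi)$ for almost every $\phi\subset\theta$. Thus $b=1$, by Lemma 7 if $j>0$ and directly if $j=0$.

The equalities in (6.2) now show that $a$ is a positive constant, that $A(\phi,\theta)$ does not depend on $\theta$, and that almost every $f_\phi$ is extremal in (6.1). By Theorem 2, $f_\phi(u)=c(\phi)\langle M_\phi u\rangle^{-r/p}$ for an invertible affine map $M_\phi$ of $\phi^\perp$.

A change of variables shows that, as a function of $\theta$, $A(\phi,\theta)$ is proportional to $|M_\phi|_{\theta\cap\phi^\perp}^{-1/q'}$. Since $0<k-j<n-j$, this is constant only if all singular values of the linear part of $M_\phi$ agree. Therefore

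$$f(\phi,u)=c(\phi)\big(\lambda(\phi)^2+|u-z(\phi)|^2\big)^{-r/2p},\qquad z(\phi)\in\phi^\perp .$$

For $j=0$ the proof is complete.

Let $j>0$. The function $U_{\phi,\theta}(v)$ is a multiple of

$$\big(\lambda(\phi)^2+|v-\Pi_{\theta^\perp}z(\phi)|^2\big)^{-r/2q}.$$

Equality in Minkowski's inequality makes these functions proportional to each other as $\phi\subset\theta$ varies. So $\lambda(\phi)$ and $\Pi_{\theta^\perp}z(\phi)$ depend only on $\theta$, for almost every flag. By Lemma 7, $\lambda$ is constant. Since $a$ is constant, so is $c$.

It remains to show that the planes $(\phi,z(\phi))$ have a common point. For almost every $\omega\in\mathbb R^n$ and almost every $\phi\subset\theta\subset\omega^\perp$, the number $\omega\cdot z(\phi)$ depends only on $(\theta,\omega)$. By Lemma 7 in $\omega^\perp$, or trivially if $k=n-1$, it equals a measurable function $\ell(\omega)$.

Choose $\phi$ uniformly, and let $\omega_1,\omega_2$ be independent standard Gaussian vectors in $\phi^\perp$. Then $\ell(\omega_1+\omega_2)=\ell(\omega_1)+\ell(\omega_2)$ almost surely. The law of $(\omega_1,\omega_2)$ is rotation invariant, and its Gram matrix has a positive Wishart density because $n-j\ge2$. So this law is equivalent to Lebesgue measure on $\mathbb R^{2n}$.

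A measurable, almost everywhere additive function is almost everywhere linear. Thus $\ell(\omega)=\omega\cdot z$ for some $z\in\mathbb R^n$, and $z(\phi)=\Pi_{\phi^\perp}z$ almost everywhere. Finally, $|u-\Pi_{\phi^\perp}z|=\operatorname{dist}(z,\tau)$ and $r/p=(n-k)/(p-1)$, which gives the stated form. ∎
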